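\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{itemsep=1pt,topsep=3pt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spn}{span}

\title{Empty monochromatic simplices in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $d\ge2$, and color $n$ points in general position in $\R^d$ red and blue. We prove that they span $\Omega(n^d)$ empty monochromatic $d$-simplices. This is tight up to a constant factor. The previous bound was $\Omega(n^{d-2/3})$.
\end{abstract}

\section{Introduction}

\paragraph{Counting empty simplices.}
A finite set $P\subset\R^d$ is \emph{in general position} if no hyperplane contains more than $d$ of its points. Any $d+1$ points of $P$ then span a simplex, which is \emph{empty} if it contains no further point of $P$. For fixed $d$, the least number of empty simplices in an $n$-point set is $\Theta(n^d)$. The upper bound is attained by random points, as shown by B\'ar\'any and F\"uredi \cite{BF}.

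\paragraph{Two colors.}
Now split $P$ into a red set $R$ and a blue set $B$. Chao, Dong and Wu \cite{CDW} discuss two counting problems in the plane. One concerns empty red-red-blue triangles when $|R|=|B|$, for which they, and independently D\'iaz-B\'a\~nez, Fabila-Monroy and Urrutia \cite{DFU}, obtained an $\Omega(n^{3/2})$ bound. The other concerns empty triangles whose vertices all have the same color. We study the second problem in every dimension.

\begin{question}\label{q}
How few empty monochromatic simplices can a two-colored set of $n$ points in general position in $\R^d$ have?
\end{question}

The answer is $O(n^d)$ by \cite{BF}. The following lower bounds have been published.
\begin{itemize}
\item For $d=2$, Aichholzer et al.\ \cite{A09} proved $\Omega(n^{5/4})$ and conjectured a quadratic bound. Pach and T\'oth \cite{PT} reached $\Omega(n^{4/3})$. See \cite{B26} for a recent extension to almost empty triangles.
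\item For general $d$, Aichholzer, Fabila-Monroy, Hackl, Huemer and Urrutia \cite{A14} proved $\Omega(n^{d-2/3})$.
\end{itemize}

Even a sharp planar bound would not settle the case $d\ge3$ by projection. If we project from $d-2$ red points, only the \emph{red} empty triangles lift to monochromatic simplices. But a planar set with equal color classes may have no empty red triangle at all \cite{CDW}.

\paragraph{Our result.}
We answer Question~\ref{q} up to a constant factor.

\begin{theorem}\label{thm}
For every $d\ge2$ there is $c_d>0$ such that, for all large $n$, every two-colored set of $n$ points in general position in $\R^d$ spans at least $c_dn^d$ empty monochromatic simplices.
\end{theorem}

The proof describes a hypothetical counterexample in four steps. Take $d$ red points, and move one of them at a time to the next red point in the rotation about the others. We first show that these moves almost always commute, so each of the $d$ points travels along its own chain. Next, one edge from each chain gives a polytope with $2d$ red vertices and $d$ blue points inside, and adding a new vertex of either color would create an empty monochromatic simplex. This forces the chains to be convex. Third, we show that the convex chains are long and rarely interrupted. Finally, they yield $\Omega(n^d)$ empty red simplices.

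Discrepancy and projection are standard in this subject \cite{A09,A14,CDW,DFU,PT}. The second step has planar precedents in work on empty pentagons. Pinchasi, Radoi\v{c}i\'c and Sharir \cite{PRS} count pairs of edges with an empty wedge between them. Astudillo-Marb\'an and Sol\'e-Pi \cite{AS} and Nicol\'as \cite{N} use convex chains visible from an edge. Our sampling arguments follow Clarkson and Shor \cite{CS}.

\section{Proof of Theorem~\ref{thm}}

We use four classical facts, all of which can be found in \cite{M}.
\begin{itemize}
\item \emph{Cutting lemma.} Given $N$ lines and $1\le s\le N$, the plane can be divided into $O(N^2/s^2)$ possibly unbounded triangles whose interiors each meet at most $s$ of the lines.
\item \emph{Zone theorem.} In an arrangement of $N$ lines, the cells met by a further line have $O(N)$ vertices in total.
\item \emph{K\H{o}v\'ari--S\'os--Tur\'an.} A graph on $s$ vertices with no $K_{2,3}$ has $O(s^{3/2})$ edges.
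\item \emph{Davenport--Schinzel.} A sequence with $L$ distinct values and no subsequence $u,v,u,v$ with $u\ne v$ changes value fewer than $2L$ times.
\end{itemize}

Suppose that the theorem fails for some $d$. Then there is a sequence of sets $P=R\cup B$, with $n\to\infty$, whose number $M$ of empty monochromatic simplices is $o(n^d)$. After a small perturbation, the coordinates are generic. Implicit constants may depend on $d$. We identify $p\in\R^d$ with $(1,p)\in\R^{d+1}$.

A \emph{tuple} is a sequence $\sigma=(a_1,\dots,a_d)$ of distinct red points, and \emph{almost all} means all but $o(n^d)$. Put $[\sigma,z]=\det(a_1,\dots,a_d,z)$. Erasing the $i$-th entry of $\sigma$ leaves a \emph{ridge} $\rho$, and $(\rho,x)$ denotes the tuple with $x$ in the blank position. The remaining points are ordered cyclically around $\rho$. We orient this order so that the points $z$ in the half-turn after $a_i$ have $[\sigma,z]>0$.

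Let $T_i\sigma$ be obtained by replacing $a_i$ with its \emph{successor}, the next red point in this order. The orbits of $T_i$ are the \emph{$i$-lists}. The open region between $a_i$ and its successor is the \emph{$i$-th sector} of $\sigma$. If its angle is less than $\pi$, it equals
\[
\{z:[\sigma,z]>0>[T_i\sigma,z]\}.
\]
Each $T_i$ permutes the tuples. Hence a property of almost all tuples holds, for almost all $\sigma$, at every tuple within a bounded number of moves $T_i^{\pm1}$ from $\sigma$. We use this without comment.

Call the $i$-th sector of $\sigma$ \emph{normal} if its angle is less than $\pi$, it contains exactly one blue point, and that point lies in the simplex spanned by $\sigma$ and $T_i\sigma$.

\begin{lemma}\label{lem:disc}
Uniformly over convex sets $C$, we have $|R\cap C|-|B\cap C|=o(n)$. Almost all sectors are normal, and the others contain $o(n^d)$ blue points in total.
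\end{lemma}

\begin{proof}
By symmetry, let $C$ contain $r$ red and $b\le r$ blue points. Around any $d-1$ red points of $C$, the other red points of $C$ define $r-d+1$ sectors. At least $r-b-d$ of these have angle less than $\pi$ and contain no blue point of $C$, and each such sector gives an empty red simplex. So $\binom r{d-1}(r-b-d)\le O(M)$, whence $r-b=O(M^{1/d}+1)=o(n)$.

All but $O(M+n^{d-1})$ sectors have angle less than $\pi$ and a blue point in their simplex. Around each ridge, the numbers of sectors and of blue points differ by $o(n)$. The second assertion follows.
\end{proof}

Given a set $G$ of $d-2$ red points, view the other points in the three-dimensional space $\R^{d+1}/\spn G$. For a linear form $\psi$ on this space, scaling the points with $\psi>0$ to $\psi=1$ gives a planar set in general position, which we call a \emph{chart of $G$}. Convex sets in a chart come from convex sets in $\R^d$. An empty triangle of a chart spans an empty simplex with $G$.

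If $\psi(a)=0$, then $a$ is a direction in the chart. We draw it pointing upwards and say that $a$ is \emph{on top}. The order around $G\cup\{a\}$ is then the order from left to right. Finally, fix a generic vector $\omega\in\R^{d+1}$. The \emph{longitude} of a point, relative to $G$, is its direction in the plane $\R^{d+1}/\spn(G,\omega)$.

\paragraph{Step 1: the moves commute.}
We begin with two planar lemmas. Regard a simple arrangement of lines as a graph of maximum degree four on its crossings, and measure distances in this graph. Note that
\begin{equation}\label{eq:between}
\text{two vertices of one line at distance $D$ have at most $2D+2$ vertices between them,}
\end{equation}
since a line separating them meets every path joining them. Two lines $x,u$ are \emph{$(w,K)$-grazing} if some vertex is within distance $w$ of both, but at distance more than $K$ from $x\cap u$.

\begin{lemma}\label{lem:graze}
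For all $w$ and $\eps>0$ there is $K$ such that a simple arrangement of at most $n$ lines has at most $\eps n^2$ pairs that are $(w,K)$-grazing.
\end{lemma}

\begin{proof}
Fix a large $s$ and put $K=w+s$. With at most $s$ lines no pair grazes, so we may take a cutting with parameter $s$. For each grazing pair, choose a path that joins its two lines, meets them only at its ends, and stays within distance $w$ of the witnessing vertex. Each path meets $O_w(1)$ others. Lines enter triangles $O(n^2/s)$ times in all, so $O(n^2/s)$ edges meet the boundary of a triangle. Thus all but $O_w(n^2/s)$ paths lie inside open triangles.

Suppose that an open triangle $\Delta$ contains $N$ of the paths. The two lines of such a path do not cross in $\Delta$, by the choice of $K$. Select $\Omega_w(N)$ disjoint paths. Keep each line with probability $1/2$, and choose one of its sides at random. A path \emph{survives} if its two lines are kept, it leaves both on their chosen sides, and it meets no other kept line. For some outcome, $\Omega_w(N)$ paths survive.

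The surviving pairs contain no $K_{2,3}$. Otherwise, if $x,u$ are adjacent in this $K_{2,3}$, then $u\cap\Delta$ lies on the chosen side of $x$, and hence so does every surviving path ending on $u$. All six paths therefore lie in the convex region cut from $\Delta$ by the five chosen sides, and they join five sides of this region. Adding a vertex outside the region gives a plane drawing of $K_{3,3}$, which is impossible.

So $N=O_w(s^{3/2})$, and there are $O_w(n^2/\sqrt s)$ grazing pairs altogether.
\end{proof}

The next lemma makes no assumption on blue triangles, which is why it applies to charts.

\begin{lemma}\label{lem:planar}
Consider a sequence of two-colored planar sets $Q$ in general position, with at most $n$ points and $o(n^2)$ empty red triangles. Suppose that the numbers of red and blue points differ by $o(n)$, uniformly over convex sets. Then there is a graph $E$ on $Q$ with $o(n^2)$ edges and the following property. For all but $o(n^2)$ pairs $(q,x)$ with $q$ red, $x$ is adjacent in $E$ to the two points before it and the two points after it in the radial order around $q$.
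\end{lemma}

\begin{proof}
Fix $\eps>0$. It suffices to achieve $O(\eps n^2)$ edges and exceptions for large $n$. Rank the points from left to right in a generic direction. By symmetry, we only treat the points to the right of $q$. Their radial order is the \emph{list} of $q$. Dualize $(\alpha,\beta)$ to the line $Y=\alpha X-\beta$, keeping the same name. The list of $q$ then consists of the lines of larger slope, in the order in which they cross $q$.

Put $w_0=\lceil1/\eps\rceil$, take $K_0$ from Lemma~\ref{lem:graze} for $w_0$ and $\eps$, and let $E$ consist of the $(w_0,K_0)$-grazing pairs. An \emph{incidence} is a triple $(q,x,x')$, where $q$ is red and $x'$ is one or two places after $x$ in its list. For all but $O(\eps n^2)$ incidences, $q\cap x$ and $q\cap x'$ are at most $w_0$ steps apart along $q$. Among these, consider the ones with $xx'\notin E$. They have $x\cap x'$ within distance $K_0$ of $q\cap x$, so each pair $x,x'$ occurs in boundedly many of them. For a small constant $\delta>0$, at most $\eps n^2$ of them have ranks of $x,x'$ differing by at most $\delta n$. Call the rest \emph{wide}. We must show that there are $O(\eps n^2)$ wide incidences.

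Put $w=\lceil2w_0/\delta\rceil$. The \emph{window} of a vertex $z$ on a red line $q$ is the part of the list that crosses $q$ within $w$ steps of $z$. We claim that there are constants $K\ge K_0+w$, $K'\ge100K$ and $\delta'>0$ such that all but $O(\eps n^2)$ vertices $z$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item Any two lines within distance $w$ of $z$ cross at distance at most $K$ or more than $K'$ from $z$. In the latter case we call them \emph{parallel}.
\item Being parallel or equal is an equivalence relation on these lines.
\item Two lines that cross within distance $K$ of $z$ have ranks differing by more than $\delta'n$.
\item No entry of the window spans an empty red triangle with $q$ and a third point. No entry of the window is next to an entry of its own color, either in the full list, or in the list restricted to ranks at most $c$ for a multiple $c$ of $\lfloor\delta'n\rfloor$.
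\end{enumerate}
For (i), take a long, rapidly increasing sequence of constants. Each $z$ violates (i) for $O_w(1)$ consecutive pairs $K,K'$ of the sequence, so some pair works for all but $\eps n^2$ vertices.

For (ii), suppose that $x,v$ are parallel to $u$ but cross within distance $K$ of $z$. Then $x,v$ belong to the set $N(u)$ of $(w,K')$-grazing partners of $u$, and $x\cap v$ is within distance $K+w$ of $u$. Keep each line of $N(u)$ with probability $1/2$. With probability $\Omega_K(1)$, the point $x\cap v$ is a vertex of a cell met by $u$. By the zone theorem, there are $O_K(\sum_u|N(u)|)$ such vertices $z$. By Lemma~\ref{lem:graze}, this is at most $\eps n^2$ when $K'$ is large in terms of $K$.

Property (iii) holds for small $\delta'$. For (iv), two adjacent red entries span an empty triangle with $q$. The number of adjacent blue pairs in any of the lists exceeds the number of adjacent red pairs by at most $o(n)$. So (iv) fails at $o(n^2)$ vertices, and the claim is proved.

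Fix a window satisfying (i)--(iv). Its parallel classes are intervals in the order of ranks. Indeed, let $x<v<x'$, where $v$ is parallel to neither $x$ nor $x'$. The line $q$ meets $x$ and $x'$ on the same side (left or right) of $x\cap x'$, while $v$ meets them on opposite sides. So on one of $x,x'$, the point $x\cap x'$ lies between the crossings with $q$ and $v$. By \eqref{eq:between}, $x$ and $x'$ are not parallel.

Next, no entry lies between two entries of lower classes. Otherwise there is a block $X$ of consecutive entries of one class, flanked by entries $v,v'$ of lower classes. By (iii), $v$ and $v'$ are adjacent in one of the restricted lists. By (iv) they have different colors, and $|X|$ is even. Say $v$ is red. The first two entries $y,x$ of $X$, counted from $v$, are blue and red. The triangle $qvx$ is not empty, so it contains $y$. Its rightmost vertex is $x$, so $x\cap y$ lies between $x\cap q$ and $x\cap v$. By \eqref{eq:between}, $x$ and $y$ are not parallel, a contradiction.

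Thus the classes first decrease and then increase along the window. The entries $x,x'$ of a wide incidence belong to different classes. Hence any given rank lies between the ranks of $x$ and $x'$ for only $O(1)$ wide incidences of the window, and the window has $O(1/\delta)$ of them. An arbitrary window has $O(w)$, and each wide incidence is in at least $w/2$ windows (we may assume $|Q|>2w$). The total is $O(n^2/(\delta w)+\eps n^2)=O(\eps n^2)$.
\end{proof}

We return to $\R^d$. Fix $i\ne j$ and a ridge $\rho$ with blank position $j$. Write $a$ for its $i$-th entry, $G$ for its other entries, and $\theta$ for the angle around $\rho$. Let $f(x)$ be the successor of $a$ in the tuple $(\rho,x)$. We only consider those $x$ for which the sector has angle less than $\pi$, so that $\theta(x)<\theta(f(x))<\theta(x)+\pi$. Observe that
\begin{equation}\label{eq:order}
\text{points $x,x'$ with $f(x)=f(x')=u$ keep their order when $a$ is replaced by $u$ in $\rho$.}
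\end{equation}
Otherwise one of them would lie in the $i$-th sector belonging to the other.

\begin{lemma}\label{lem:ds}
\begin{enumerate}[label=(\alph*)]
\item If $\theta(x)<\theta(x')<\theta(u)<\theta(v)<\theta(x)+\pi$, then $f(x)=u$ and $f(x')=v$ cannot both hold.
\item If $f$ takes $L$ values on a set of red points, listed in order around $\rho$, then it changes value $O(L)$ times.
\end{enumerate}
The same holds if $f(x)$ is the next point of either color. The mirror statements hold for predecessors.
\end{lemma}

\begin{proof}
(a) The four points lie in a chart of $G$ with $a$ on top. If $f(x)=u$, then $x'$ and $v$ are below the line $xu$. So $u$ is above the line $x'v$, and $f(x')\ne v$.

(b) It suffices to treat $0<\theta(x)<\pi$. Cut this interval at the angles of the $L$ values and of their antipodes. Between consecutive cuts, $\theta(f(x))$ is non-increasing by (a). Say that $x$ has the first type if $\theta(f(x))<\pi$, and the second type otherwise. The type changes $O(L)$ times. If $\theta(u)<\theta(v)$, then (a) excludes the pattern $u,v,u$ within the first type, and the pattern $v,u,v$ within the second. Now apply the Davenport--Schinzel bound to each type.
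\end{proof}

For a tuple $\sigma$, let $a_i^t$ be the $i$-th entry of $T_i^t\sigma$. These points form the $i$-th \emph{chain}, and consecutive ones form its \emph{edges}. For $\mathbf t\in\mathbb Z^d$, put $\sigma(\mathbf t)=(a_1^{t_1},\dots,a_d^{t_d})$. We call $\sigma$ \emph{$K$-regular} if, for all $\mathbf t\in[-K,K]^d$ and all $i$,
\begin{itemize}
\item $\sigma(\mathbf t)$ is a tuple, and $T_i$ acts on it by increasing $t_i$ by one;
\item its $i$-th sector is normal, and the blue point in it depends only on $i$ and $t_i$.
\end{itemize}

\begin{lemma}\label{lem:grid}
For every $K$, almost all tuples are $K$-regular.
\end{lemma}

\begin{proof}
Apart from $o(n^{d-2})$ choices, a set $G$ of $d-2$ red points lies in $o(n^2)$ empty red simplices. By Lemma~\ref{lem:disc}, Lemma~\ref{lem:planar} applies uniformly to all charts of such $G$.

Choose $r$ directions that divide the longitudes, taken modulo $\pi$, into groups of $O(n/r)$ points. The half-circles that they bound give $2r$ charts. For a red point $q$, the vectors $\pm\omega$ split the order around $G\cup\{q\}$ into two halves. Each half lies with $q$ in one of the charts, except for $O(n/r)$ points. So for all but $O(n/r)$ points $x$, one chart contains $q$, $x$, and the two neighbors of $x$ on each side. Take the union of the graphs from Lemma~\ref{lem:planar}, and let $r\to\infty$ slowly.

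We obtain graphs $E_G$ with $o(n^d)$ edges in total. For almost all $\sigma$, with $G$ the set of entries other than $a_i,a_j$, the point $a_i$ is adjacent in $E_G$ to its successor and to the blue point in its sector. By Lemma~\ref{lem:ds}(b), these two points are the same for $\sigma$ and $T_j\sigma$, for almost all $\sigma$. If this holds for all $i\ne j$, and all sectors are normal, at every tuple within $d(K+1)$ moves of $\sigma$, then $\sigma$ is $K$-regular.
\end{proof}

\paragraph{Step 2: the chains are convex.}
Let $\sigma$ be $3$-regular. Let $Z(\sigma)$ be the set of $z\in P$ for which the numbers $[\sigma(\mathbf t),z]$, $\mathbf t\in[-3,3]^d$, are neither all positive nor all negative. Such a point is an entry of some $\sigma(\mathbf t)$, or lies in one of its sectors, or lies in the opposite of one. Around each ridge, a point is in only one sector and one opposite sector. Therefore
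\begin{equation}\label{eq:Z}
\sum_\sigma|Z(\sigma)|=O(n^d).
\end{equation}

The \emph{box} of $\sigma$ is the set $\beta$ of the $2d$ points $a_i^0,a_i^1$. Its \emph{corners} are the tuples $\sigma(\mathbf t)$ with $\mathbf t\in\{0,1\}^d$. At a corner with $t_i=0$ we have $[\sigma(\mathbf t),a_i^1]>0$, and at a corner with $t_i=1$ we have $[\sigma(\mathbf t),a_i^0]<0$. The box is \emph{rigid} if there is no red $z\notin\beta$ for which all points of $\beta$ are vertices of $\conv(\beta\cup\{z\})$.

\begin{lemma}\label{lem:rigid}
Almost all tuples have rigid boxes.
\end{lemma}

\begin{proof}
Let $y_i$ be the blue point in the $i$-th sector. It lies in $\conv\beta$. The $y_i$ are distinct, because $[T_i\sigma,y_i]<0<[T_i\sigma,y_j]$ for $j\ne i$. Let $\sigma^+=\sigma(1,\dots,1)$. On $\conv\beta$ we have $[\sigma,\cdot]\ge0\ge[\sigma^+,\cdot]$. Conversely, let $p\in P\setminus\beta$ satisfy these inequalities. Along a monotone path of corners from $\sigma$ to $\sigma^+$, its sign changes from positive to negative at some step. So $p$ lies in the sector of that step and is one of the $y_i$.

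Suppose that $z$ shows $\beta$ not to be rigid. Among the points $p\in P\cap\conv(\beta\cup\{z\})$ outside $\beta\cup\{y_1,\dots,y_d\}$, choose one with $\conv(\beta\cup\{p\})$ minimal. This polytope contains only $\beta$, the $y_i$ and $p$, and all points of $\beta$ are vertices of it. Also $[\sigma,p]<0$ or $[\sigma^+,p]>0$. If $p$ is red, it spans an empty simplex with $\sigma$ or with $\sigma^+$, respectively. This accounts for $O(M)$ tuples. If $p$ is blue, it spans an empty simplex with $y_1,\dots,y_d$. By \eqref{eq:Z}, it remains to show that each sequence $(y_1,\dots,y_d)$ arises from $O_w(1)$ tuples with $|Z(\sigma)|\le w$.

Let $e_i$ be the segment $a_i^0a_i^1$. Let $C_i$ be the intersection of the $2^{d-1}$ simplices spanned by $e_i$ and one end of each other $e_k$. It contains $e_i$, and its interior $C_i^\circ$ contains $y_i$. We claim that any points $c_i\in C_i^\circ$ span a hyperplane that strictly separates the ends of each $e_i$.

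The set of sequences $(c_i)$ with this property is open. By multilinearity, it includes those close to the midpoints of the $e_i$. Since $\prod C_i^\circ$ is connected, we only need to show that the set is closed. A limit sequence lies on a hyperplane that meets every $e_i$. Any such hyperplane separates strictly. Otherwise some $e_i$ lies in a closed half-space bounded by it. So does one of the simplices defining $C_i$, and then $c_i$ is not on the hyperplane. The limit sequence is also affinely independent, since otherwise we could rotate the hyperplane about it until it first hits a point of $\beta$. This proves the claim.

By multilinearity, a point of $P$ on a hyperplane meeting every $e_i$ belongs to $Z(\sigma)$. Apply the claim with $c_k=y_k$ for $k\ne i$, while $c_i$ moves from $y_i$ towards $a_i$. It shows that at most $w$ points lie between $y_i$ and $a_i$ in the order around $\{y_k:k\ne i\}$. So there are at most $2w+2$ choices for each $a_i$.
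\end{proof}

For $j\ne k$, let $\varphi_{jk}(z)$ be the determinant obtained from $[\sigma,a_j^1]$ by replacing $a_k$ with $z$. It vanishes at $a_j^1$ and at the entries other than $a_k$. If $\sigma$ is $K$-regular, it is positive at $a_k^t$ for $|t|\le K$.

\begin{lemma}\label{lem:side}
For almost all tuples and all distinct $i,j,k$, the function $\varphi_{jk}$ is positive at $a_i^{-1}$ or at $a_i^1$.
\end{lemma}

\begin{proof}
Fix $K$. We may assume that $\sigma$ is $K$-regular and that all boxes formed by the edges of its chains, between $-K$ and $K$, are rigid. Fix $l$ and $|t|<K$, and let $H$ consist of the ends of one edge from each chain other than the $l$-th. Then
\begin{equation}\label{eq:swallow}
a_l^t\in\conv\bigl(H\cup\{a_l^{t-1},a_l^{t+1}\}\bigr).
\end{equation}
Indeed, add $a_l^{t+1}$ to the box $H\cup\{a_l^{t-1},a_l^t\}$. The first corner of this box and the last corner of the box $H\cup\{a_l^t,a_l^{t+1}\}$ span supporting hyperplanes of the resulting set. So every point except $a_l^t$ is a vertex, and rigidity gives \eqref{eq:swallow}.

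Write $\varphi=\varphi_{jk}$, and consider the chains other than the $j$-th and $k$-th. Call the $i$-th chain \emph{tangent} if $\varphi(a_i^t)<0$ for all $0<|t|\le K$. A \emph{valley} is a point $a_i^t$, with $|t|<K$, at which $\varphi$ is negative and smaller than at $a_i^{t\pm1}$. If $\varphi$ is negative at both $a_i^{\pm1}$ and the chain is not tangent, then it has a valley with value at most $\max\varphi(a_i^{\pm1})$.

Suppose that the conclusion fails and that no chain is tangent. Then there is a valley. Take the lowest one, $a_l^t$, and let $\lambda<0$ be its value. In each other chain under consideration, one of $a_i^{\pm1}$ has value greater than $\lambda$, or else there would be a lower valley. So each of these chains has an edge with both values greater than $\lambda$. The $j$-th and $k$-th chains have such edges too. This contradicts \eqref{eq:swallow}.

Finally, the $i$-th chain cannot be tangent for both $\sigma$ and $T_i^t\sigma$ with $0<t\le K$. The value of the first function at $a_i^t$ and that of the second at $a_i^0$ differ by an exchange of two columns, so they have opposite signs. Thus $O(n^d/K)$ regular tuples have a tangent chain, and $K$ is arbitrary.
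\end{proof}

Call $\sigma$ \emph{good} if it is $3$-regular, the boxes of $\sigma(\mathbf t)$ are rigid for $\mathbf t\in\{-1,0\}^d$, and it satisfies Lemma~\ref{lem:side}. Almost all tuples are good. Good tuples are \emph{$j$-mates} if they have the same points $a_i^{-1},a_i^0,a_i^1$ for all $i\ne j$. These points form $3^{d-1}$ ridges with blank position $j$, including the common ridge $\rho$. Write $x^+$ for the successor of $x$ around $\rho$. For the members $(\rho,x)$ of a class of mates, all the points $x$ and $x^+$ lie in a half-turn. By \eqref{eq:order}, they have the same linear order around all $3^{d-1}$ ridges.

\begin{lemma}\label{lem:convex}
Let $(\rho,x')$, $\sigma=(\rho,x)$ and $(\rho,x'')$ be $j$-mates with $x'\le x\le x''$. Let $z$ be a red point lying weakly between $x'$ and $x''^+$ around all $3^{d-1}$ ridges. Then the functions of $\sigma$ satisfy $\varphi_{jk}(z)\le0$ for all $k\ne j$.
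\end{lemma}

\begin{proof}
Suppose that $\varphi_{jk}(z)>0$. Form a box $\beta$ from $xx^+$, from $a_k^0a_k^1$, and, for each other $i$, from an edge at $a_i^0$ on which $\varphi_{jk}\ge0$. The hypotheses imply $z\notin\beta$. The hyperplane $\varphi_{jk}=0$ supports $\beta\cup\{z\}$, so $x$ and $x^+$ are vertices of its hull. The first ends of the other $d-1$ edges span a supporting hyperplane with $x'$, and their second ends span one with $x''^+$. So they are vertices as well, contrary to rigidity.
\end{proof}

Let $G$ consist of the entries of $\rho$ other than $a_k$. In a chart of $G$ with $a_k$ on top, the conclusion says that $z$ is on or below the line $xx^+$. In particular,
\begin{equation}\label{eq:hull}
\text{the segments $xx^+$ of a class of mates are edges of the upper hull of their union.}
\end{equation}

\paragraph{Step 3: long runs of mates.}
Other points may lie between consecutive mates, and we need to show that there are few of them. Given $\sigma$ and $i\ne j$, write $a=a_i$ and $x=a_j$, and let $G$ be the set of other entries. A point is \emph{ahead of $a$} if it is on the same side of $\spn(G,\omega,a)$ as $x$. It is \emph{close to $a$} if at most $\eta n$ longitudes lie in the shorter arc between its longitude and that of $a$. A good tuple is \emph{very good} if, for all $i\ne j$,
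\begin{enumerate}[label=(V\arabic*),leftmargin=3em]
\item $a_i^{-1},a,a_i^1$ lie on the same side of $\spn(G,\omega,x)$;
\item exactly one of $a_i^{\pm1}$ is ahead of $a$, and it is close to $a$;
\item $x$ is not close to $a$.
\end{enumerate}
By (V1), for $u=a_i^{\pm1}$, exactly one of $a,u$ is ahead of the other.

\begin{lemma}\label{lem:very}
For some $\eta=\eta(n)\to0$, almost all tuples are very good.
\end{lemma}

\begin{proof}
Fix $\eta$ and $K$. Condition (V3) fails for $O(\eta n^d)$ tuples. For almost all $\sigma$, the tuples $T_i^t\sigma$ with $|t|\le K$ are $i$-mates, and their $i$-th entries lie on one side of $\spn(G,\omega,x)$. View that side as a chart with $x$ on top and $\omega$ horizontal. There, being ahead means being higher. By \eqref{eq:hull}, the heights of the $a_i^t$ first increase and then decrease. Hence (V2) fails for only $O(1/\eta)$ values of $t$. By averaging, it fails for $O(n^d/(\eta K))+o(n^d)$ tuples. Let $K\to\infty$, and then let $\eta\to0$ slowly.
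\end{proof}

Fix a large constant $w$. Call $\sigma$ \emph{eligible} if $|Z(\sigma)|\le w$ and both $\sigma$ and all $T_i^{\pm1}\sigma$ are very good. A \emph{$j$-rail} is a maximal set of eligible tuples having the same points $a_i^t$ for all $i\ne j$ and $|t|\le2$. Its \emph{nearby ridges} are its common ridge $\rho$ and the $2d-2$ ridges obtained by replacing one $a_i$ with $a_i^{\pm1}$.

\begin{lemma}\label{lem:pieces}
Every $j$-rail can be cut into $O(w)$ pieces of consecutive members with the following property. Let a piece run from $\sigma'=(\rho,x')$ to $\sigma''=(\rho,x'')$. Let $z\notin Z(\sigma')\cup Z(\sigma'')$ be a red point between $x'$ and $x''$ around $\rho$. If $(\tilde\rho,z)$ is very good for every nearby ridge $\tilde\rho$, then $(\rho,z)$ is a $j$-mate of $\sigma'$.
\end{lemma}

\begin{proof}
Let $x_1<\dots<x_\mu$ be the $j$-th entries of the members, and put $Z_0=Z(\rho,x_1)\cup Z(\rho,x_\mu)$. For each $i\ne j$ and each $b\in\{a_i^{-1},a_i^0,a_i^1\}$, we make the following cuts. Let $G$ be the set of entries of $\rho$ other than $a_i$, and let $\tilde\rho$ be the nearby ridge formed by $G$ and $b$. The tuples $(\tilde\rho,x_p)$ are $j$-mates.
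\begin{itemize}
\item Cut between $x_p$ and $x_{p+1}$ if the gap between them around $\tilde\rho$ contains $\pm\omega$ or a point of $Z_0$.
\item View each side of $\spn(G,\omega,b)$ as a chart with $b$ on top and $\omega$ horizontal. Let $\ell_p$ be the line $\varphi_{ji}=0$ of the tuple $(\tilde\rho,x_p)$. By Lemma~\ref{lem:convex}, the slopes of these lines are non-increasing within each chart. Cut where the slope changes sign.
\end{itemize}
This makes $O(w)$ cuts in all.

Take a piece and a point $z$ as in the statement. Fix $i\ne j$ and one of the edges $a_i^{-1}a_i^0$, $a_i^0a_i^1$. We show that its ends are also consecutive, in the same direction, around $G\cup\{z\}$. Name the ends $b,c$ so that $c$ is ahead of $b$. Because of the cuts at $\pm\omega$, this naming is the same for all members of the piece. We work around the ridge $\tilde\rho$ formed by $G$ and $b$. Since $z\notin Z(\sigma')\cup Z(\sigma'')$, it is between $x'$ and $x''$ around $\tilde\rho$ too. We may assume that it lies strictly between members $x_p,x_{p+1}$ of the piece.

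By (V2) for $(\tilde\rho,z)$, one neighbor $s$ of $b$ is ahead of $b$ and close to it. By symmetry, let $s$ be the successor. Let $u$ be the successor of $b$ for the members of the rail. If $s=u$, then $u$ is ahead of $b$, so $u=c$ by (V2), and we are done.

Suppose that $s\ne u$. The points $x_p,z,x_{p+1},s$ lie in one chart. By (V3), $s$ is higher than $x_p$ and $x_{p+1}$. Also $s$ comes after $z$, and $\theta(x_{p+1})<\theta(u)<\theta(x_p)+\pi$. If $s$ came after $x_{p+1}$, then Lemma~\ref{lem:ds}(a) would be violated, by $z,x_{p+1},s,u$ if $s$ precedes $u$, and by $x_p,z,u,s$ otherwise. So $s$ is in the gap between $x_p$ and $x_{p+1}$.

This gap was not cut, so $s\notin Z_0$. Lemma~\ref{lem:convex}, applied with $x_1$ and $x_\mu$, puts $s$ on or below both $\ell_p$ and $\ell_{p+1}$. Then $\ell_p$ has positive slope and $\ell_{p+1}$ has negative slope. So the gap was cut after all, a contradiction.
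\end{proof}

We now compare the lengths of rails with the number of times a simplex can be counted. For $i\ne j$, the \emph{flag} $F_{ij}(\sigma)$ is the ordered pair of ridges obtained by erasing the $j$-th entries of $\sigma$ and $T_i\sigma$. The \emph{multiplicity} $m(F)$ is the number of tuples with flag $F$. Put
\[
m_j(\sigma)=\min\bigl\{m(F_{ij}(T_i^t\sigma)):i\ne j,\ -2\le t\le1\bigr\}.
\]
This quantity is constant on each $j$-rail.

\begin{lemma}\label{lem:long}
The sum of $m_j$ over all $j$-rails is $O(n^d)$.
\end{lemma}

\begin{proof}
Let $S$ be a set of flags with blank position $j$, regarded as a graph on ridges. A rail is determined by its ridge $\rho$ and $2d-2$ paths of two flags starting at $\rho$. We claim that $O(|S|)$ rails have all these flags in $S$.

Around any ridge $\rho'$, consider the tuples whose two adjacent flags in direction $i$ belong to $S$ and have normal sectors. By Lemma~\ref{lem:ds}(b), this pair of flags changes $O(\deg\rho')$ times. So only $O(|S|)$ different paths of two flags occur in our rails.

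Now list the members of our rails with ridge $\rho$ in order. The first flag of each path changes $O(\deg\rho)$ times. By \eqref{eq:order}, the members sharing a first flag $\rho\rho'$ have the same order around $\rho'$. So among them the second flag changes $O(L)$ times, where $L$ is the number of paths that start with $\rho\rho'$. Summing over $\rho$ gives $O(|S|)$ changes, which proves the claim.

Apply the claim to the set $S_h$ of flags of multiplicity at least $h$. The sum in the lemma is $O(\sum_{h\ge1}|S_h|)=O(\sum_Fm(F))=O(n^d)$.
\end{proof}

\paragraph{Step 4: counting.}
We use the fact that a minimal cover by intervals covers each entry of a list at most twice. In particular, if nonnegative weights on a list have sum $W$, then at most $2W/\xi$ entries lie in an interval of average weight greater than $\xi$.

\begin{proof}[Proof of Theorem~\ref{thm}]
In a $j$-list, give a very good tuple weight $0$. Give any other tuple weight $1$ plus the number of blue points in its $j$-th sector. The total weight is $o(n^d)$ by Lemmas~\ref{lem:disc} and~\ref{lem:very}. Let $\xi=\xi(n)\to0$ slowly. Call an eligible tuple $\sigma$ \emph{fine} if, for every $j$,
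\begin{enumerate}[label=(F\arabic*),leftmargin=3em]
\item every interval of a $j$-list containing $\sigma$ or some $T_i^{\pm1}\sigma$ has average weight at most $\xi$;
\item $m_j(\sigma)\ge1/\xi$;
\item the piece of the $j$-rail containing $\sigma$ has at least $m_j(\sigma)/C$ members.
\end{enumerate}
Almost all tuples satisfy (F1), and almost all satisfy (F2) by Lemma~\ref{lem:grid}. By \eqref{eq:Z}, all but $O(n^d/w)$ tuples are eligible. By Lemmas~\ref{lem:pieces} and~\ref{lem:long}, (F3) fails for $O(wn^d/C)$ of them. We can therefore fix $w$ and then $C$ so that, for at least half of the tuples $\sigma$, all $T_j^t\sigma$ with $1\le j\le d$ and $|t|\le2$ are fine.

For such a $\sigma$, choose the flag $F_{jk}(T_j^t\sigma)$ of least multiplicity among all $j\ne k$ and $-2\le t\le1$. The fine tuple $\tau=T_j^t\sigma$ satisfies
\begin{equation}\label{eq:light}
m(F_{jk}(\tau))\le m_j(\sigma)=m_j(\tau).
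\end{equation}
Each $\tau$ arises from $O(1)$ tuples $\sigma$, and $|R|=(1/2+o(1))n$. So we can fix $j\ne k$ for which $\Omega(n^d)$ fine tuples satisfy $m(F_{jk}(\tau))\le m_j(\tau)$. Call them \emph{light}.

For a light $\tau$, let $I(\tau)$ be the interval of its $j$-list from the first to the last member of its piece. By (F2), (F3) and \eqref{eq:light}, we have $|I(\tau)|\to\infty$ and $m(F_{jk}(\tau))\le C|I(\tau)|$. Around each nearby ridge, the corresponding interval has at most $|I(\tau)|+2w$ entries. So Lemma~\ref{lem:pieces} and (F1) show that all but $o(|I(\tau)|)$ entries of $I(\tau)$ are mates of $\tau$. Call the red points of the other entries, and the blue points in their sectors, \emph{obstacles}. By (F1), there are $o(|I(\tau)|)$ obstacles. These estimates are uniform in $\tau$.

Within each class of mates, merge overlapping intervals $I(\tau)$. Each resulting interval $J$ still has $o(|J|)$ obstacles, as we see by taking a minimal cover. Its other entries belong to the class, and no tuple plays this role for two intervals. Hence $\sum_J|J|=O(n^d)$. Let $L_J$ be the number of light tuples of the class in $J$, so that $\sum_JL_J=\Omega(n^d)$.

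Fix $J$, with ridge $\rho$, and let $G$ be the set of entries of $\rho$ other than $a_k$. Work in a chart of $G$ with $a_k$ on top that contains the whole class and its successors. Consider the triangles $zxx^+$, where $(\rho,x)$ and $(\rho,z)$ are members of the class in $J$, the first is light, and $z\notin\{x,x^+\}$. There are at least $L_J|J|/2$ of them.

Only obstacles can lie inside these triangles. Indeed, by \eqref{eq:hull}, the red point of each member is a vertex of the upper hull, and the blue point in its sector lies above the corresponding edge. For fixed $z$, the triangles have disjoint interiors. So only $o(|J|^2)$ of the triangles are nonempty. Each of the others spans an empty red simplex with $G$.

Charge $1/m(F_{jk}(\rho,x))\ge1/(C|J|)$ to that simplex. A simplex can be labeled as $(G,x,x^+,z)$, with $G$ ordered, in at most $(d+1)!$ ways. A labeling determines the flag $F$, and at most $m(F)$ tuples charge through it. Consequently,
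\[
(d+1)!\,M\ \ge\ \sum_J\frac{L_J|J|/2-o(|J|^2)}{C|J|}
\ =\ \frac1{2C}\sum_JL_J-o(n^d)\ =\ \Omega(n^d).
\]
This contradicts $M=o(n^d)$.
\end{proof}

\section{Concluding remarks}

We have not estimated $c_d$. The repeated choice of scales in Lemma~\ref{lem:planar} would make any value extracted from this proof extremely small.

The argument needs exactly two colors, both for the alternation in Lemma~\ref{lem:disc} and for the two cases in Lemma~\ref{lem:rigid}. In the plane this restriction is necessary, since three colors can avoid empty monochromatic triangles altogether \cite{DHKS}. For $d\ge3$, large three-colored sets still contain empty monochromatic simplices \cite{A14}, which suggests the following problem.

\begin{question}
For fixed $d\ge3$, what is the order of the least number of empty monochromatic simplices in a three-colored set of $n$ points in general position in $\R^d$?
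\end{question}

\end{document}
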